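\documentclass{elsarticle}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newproof{proof}{Proof}
\newdefinition{definition}[theorem]{Definition}
\newdefinition{example}[theorem]{Example}
\newdefinition{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Recovering dilation groups from coarse geometry:
quasi-isometries of abelian-by-nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study semidirect products $E\rtimes Q$ of a real vector space with a
nilpotent Lie group acting with real, nonzero weights. These are the
completely solvable Lie groups with abelian exponential radical. Their
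asymptotic cones carry no information about the unipotent part of the action.

We prove that quasi-isometries determine the whole action: if two such groups
are quasi-isometric, then the matrix groups acting on $E$ are conjugate. No
diagonalizability, unimodularity or curvature assumption is made. This proves
Cornulier's conjecture, that quasi-isometric completely solvable groups are
isomorphic, among groups with abelian exponential radical and trivial centre.
We deduce the quasi-isometric classification of $\R^m\rtimes_Y\R$ for arbitrary
real matrices $Y$. We also show that two nilpotent admissible dilation groups
have the same wavelet coorbit spaces, up to a linear change of variables, if
and only if their affine groups are quasi-isometric.
\end{abstract}

\maketitle

\section{Introduction}

Two classification problems meet in this paper. The first comes from wavelet
theory. An admissible dilation group $H<\GL(\R^d)$ defines a wavelet transform
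on the affine group $\R^d\rtimes H$, and thereby a scale of \emph{coorbit
spaces} \cite{FG}, which describe the signals that are sparse for this
transform. F\"uhr and Koch \cite{FK} showed that two dilation groups have the
same coorbit spaces precisely when their open dual orbits agree and one specific
map between the groups is a quasi-isometry, under a mild condition on stabilizers. Their criterion was extended to
reducible representations in \cite{FVV}, and dimension two is treated
exhaustively in \cite{AFJ}. In \cite[Remark 5.8]{FK} they point out two
limitations. The abstract quasi-isometry class of $H$ does not determine the
coorbit spaces. Moreover, the quasi-isometry classes themselves were not known
even for the groups $\R^m\rtimes_Y\R$, where $t\in\R$ acts by $\exp(tY)$.

The second problem is the classification of connected Lie groups up to
quasi-isometry. Each of them is quasi-isometric to a \emph{completely solvable}
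group, that is, a closed connected group of real upper triangular matrices
\cite{C08}. Cornulier conjectured that quasi-isometric completely solvable
groups are isomorphic \cite[Conjecture 19.113]{C18}. The results closest to
ours are the following:
\begin{itemize}
\item Farb and Mosher \cite{FM} recovered Jordan forms from quasi-isometries of
groups $\R^m\rtimes_Y\R$ that coarsely permute the cosets of $\R^m$; see
\cite{Wh} for more general fibre-preserving maps.
\item Xie \cite{Xie} classified the groups $\R^m\rtimes_Y\R$ for which all
eigenvalues of $Y$ have positive real part; see also \cite{CP}.
\item Eskin, Fisher and Whyte \cite{EFW} classified the three-dimensional
groups of Sol type by coarse differentiation. Peng \cite{Peng} extended their
method to nondegenerate unimodular groups $\R^m\rtimes\R^k$, and Ferragut
\cite{Fer} to non-unimodular horospherical products of two negatively curved
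groups.
\item Grayevsky and Pallier \cite{GP}, building on \cite{KKL,Pal}, showed that
the group obtained by deleting the unipotent part of the action is an
invariant, among groups for which it is a direct product of suitable
nonpositively curved factors.
\item The preprint \cite{OAI} proves that being virtually polycyclic is a
quasi-isometry invariant of finitely generated groups. That statement allows
the ambient Lie group to change.
\end{itemize}

The groups of wavelet theory show what these results leave out. Already the
isotropic shearlet group in dimension two leads to
\begin{equation}\label{eq:ex}
\R^2\rtimes\left\{\begin{pmatrix}a&b\\0&a\end{pmatrix}:a>0,\ b\in\R\right\}.
\end{equation}
This group is not unimodular, and it has quasi-isometries that do not respect
the cosets of $\R^2$ (Remark~\ref{rem:zyg}). It is also sublinearly bilipschitz
equivalent to the product of $\R$ with hyperbolic $3$-space \cite{C11,GP}, so
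asymptotic cones cannot detect that the parameter $b$ acts at all. In higher
dimensions the unipotent part of the action can encode an arbitrary local
commutative algebra with residue field $\R$, or an arbitrary nilpotent Lie
algebra. Our aim is to recover all of this information.

\subsection{Structure and overview of the paper}

Let $\mathscr C$ be the class of completely solvable groups whose exponential
radical, the last term of the lower central series, is abelian. Its members
are of the form $G=E\rtimes_\rho Q$, with $E$ a vector space and $Q$ nilpotent.
We answer three questions:
\begin{enumerate}
\item How much of the action $\rho$ is determined by the coarse geometry of $G$?
\item When are two groups $\R^m\rtimes_Y\R$ quasi-isometric?
\item For nilpotent dilation groups, does the coarse geometry of the affine
group determine the coorbit spaces?
\end{enumerate}
The main result, Theorem~\ref{thm:main}, states that \emph{if $G,G'\in\mathscr
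C$ are quasi-isometric, then $\rho(Q)$ and $\rho'(Q')$ are conjugate, and
$Q,Q'$ have the same associated Carnot group}. In particular $G\cong G'$ if $G$
has trivial centre, or if $Q$ is abelian.

Section~\ref{sec:prelim} describes the class $\mathscr C$ and its asymptotic
cones, which are fibre products of $\R$-trees over a Carnot group.
Section~\ref{sec:cones} shows that every bilipschitz homeomorphism between such
spaces induces maps between the trees. The idea of differentiating along many
flats at once comes from \cite{EFW,Peng}. We carry it out in the cone, with a
Ramsey argument and without measures or volume counts.

Section~\ref{sec:ell} turns a quasi-isometry into a homeomorphism $E\to E'$
that takes $\rho(Q)$-ellipsoids approximately to $\rho'(Q')$-ellipsoids. The
passage from cones back to groups follows \cite{KKL}, the use of an invariant
measure on a space of quasi-isometries follows \cite{Sh}, and the comparison
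of length and volume is modelled on conformal dimension \cite{P89b}.

Section~\ref{sec:main} replaces this homeomorphism by a linear map. This is
where the unipotent part is recovered. The homeomorphism need not be
differentiable anywhere, but its distributional derivative satisfies a linear
differential equation, and this makes an averaging argument possible.

Section~\ref{sec:appl} answers the second and third questions, in
Theorems~\ref{thm:cyclic} and \ref{thm:wav}.

\section{Fundamentals of abelian-by-nilpotent groups and their cones}
\label{sec:prelim}

Connected Lie groups carry left invariant Riemannian metrics, and $|g|$ is the
distance of $g$ from the identity. The letters $C,c,m$ in estimates denote
positive constants that may change from line to line. We fix a nonprincipal
ultrafilter on $\mathbb N$. Objects attached to a second group or space are
primed.

\subsection{The groups}

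Let $G\in\mathscr C$, and decompose its Lie algebra with respect to a Cartan
subalgebra. The nonzero root spaces lie in the exponential radical, so they
commute. Their sum is therefore an ideal with nilpotent quotient, and it equals
the exponential radical. Thus $G=E\rtimes_\rho Q$, where $Q$ is simply
connected nilpotent and all weights of $Q$ on the vector space $E$ are real and
nonzero. Conversely, every such product belongs to $\mathscr C$. We put
$H=\rho(Q)$.

Collecting positively proportional weights gives a decomposition
$E=E_1\oplus\dots\oplus E_n$ into \emph{blocks}. We write $x_i$ and $h_i$ for
the components of $x\in E$ and $h\in H$, and $B_i$ for the closed unit ball of
$E_i$. Let $\alpha_i(h)=-\log\det h_i$, viewed also as a character of $Q$ and
$G$. Then $E_i=\bigoplus_\lambda E_{i,\lambda}$, where $h$ acts on
$E_{i,\lambda}$ as $e^{-\lambda\alpha_i(h)}$ times a unipotent map. The
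\emph{exponents} $\lambda$ are positive, and
\begin{equation}\label{eq:sum}
\textstyle\sum_\lambda\lambda\dim E_{i,\lambda}=1 .
\end{equation}
Fix one-parameter subgroups $a^i_t$ of $Q$ with $\alpha_i(a^i_t)=t$, and define
left invariant functions on $G\times G$ by
\[
\delta_i\big((x,q),(y,r)\big)=|\alpha_i(q)-\alpha_i(r)|
+\log\big(1+|\rho(q)^{-1}(y_i-x_i)|\big).
\]
We use three standard facts.
\begin{enumerate}
\item[(F1)] A homomorphism of simply connected nilpotent groups is linear in
exponential coordinates. Hence its image is closed, its kernel is connected,
and the preimage of a compact set lies in the product of the kernel with a
compact set. This applies to $\rho$, and to the actions of connected subgroups
of $H$ on invariant subspaces and quotients.
\item[(F2)] The unipotent part of $\rho(q)$ has norm at most $C(1+|q|)^m$.
\item[(F3)] Up to multiplicative and additive constants, the metric of $G$ is
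$d_Q+\sum_i\delta_i$. This is the exponential distortion of $E$; see
\cite{Os,C08}.
\end{enumerate}

The next lemma converts slow growth into an algebraic identity.

\begin{lemma}\label{lem:chev}
Let $U<\GL(E)$ be a connected Lie group of unipotent matrices, and let
$A:\R\to\mathrm{SL}(E)$ be a polynomial map with $A(0)=I$. If
$\inf_{u\in U}\|uA(s)\|=O(\log^m s)$ as $s\to\infty$, then $A(\R)\subset U$.
\end{lemma}

\begin{proof}
The group $U$ is algebraic and has no nontrivial rational characters. By
Chevalley's theorem \cite[Theorem 5.1]{Bo}, it is the stabilizer of a vector
$v$ in a rational representation of $\mathrm{SL}(E)$. The polynomial
$A(s)^{-1}v=(uA(s))^{-1}v$ grows at most like a power of $\log s$, so it is
constant. \qed
\end{proof}

\subsection{Fibre products of trees}

We consider $\R$-trees $T$ with a distinguished end and a Busemann function
$b$, the \emph{level}, which tends to $-\infty$ at that end. A point $x$ has
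one \emph{ancestor} at each level $s\le b(x)$. The highest common ancestor
$x\wedge y$ of two points is their \emph{meet}, and
$d(x,y)=b(x)+b(y)-2b(x\wedge y)$. A \emph{line} is an isometric map
$\xi:\R\to T$ with $b(\xi(t))=t$. Two lines \emph{split at level $s$} if they
agree exactly on $(-\infty,s]$. From now on, \emph{tree} means such a space in
which every point lies on infinitely many lines that split pairwise at that
point.

The map taking a point of $\{b\ge s\}$ to its ancestor at level $s$ is
continuous, with values in an ultrametric space. This gives the following
principle.
\begin{enumerate}
\item[(P)] Along a path in $\{b\ge s\}$, the ancestor at level $s$ is constant.
Hence, if two paths start at $x$ and $y$ and stay strictly above the level of
$x\wedge y$, their endpoints are distinct and have meet $x\wedge y$.
\end{enumerate}

\begin{definition}
Let $N$ be a Carnot group with a sub-Riemannian metric, and identify its
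horizontal layer with $V=N/[N,N]$. Let $\alpha_1,\dots,\alpha_n\in V^*$ be
distinct and of norm one, and let $T_1,\dots,T_n$ be trees. The associated
\emph{fibre product} is
\[
X=\{z=(a,z_1,\dots,z_n)\in N\times T_1\times\dots\times T_n:\
b(z_i)=\alpha_i(a)\text{ for all }i\},
\]
with the maximum metric and the projection $\pr(z)=a$. We denote by $v_i\in V$
the unit vector with $\alpha_i(v_i)=1$. A tuple $\xi=(\xi_i)$ of lines defines
a \emph{flat}, namely the isometric embedding
$\xi(a)=(a,\xi_1(\alpha_1(a)),\dots,\xi_n(\alpha_n(a)))$ of $N$.
\end{definition}

Since $N$ is proper and self-similar, pointed ultralimits of rescaled copies of
$X$ are fibre products with the same $N$ and $\alpha_i$. We use two cases:
\emph{ultrapowers}, with no rescaling, and \emph{blow-ups} at a point.

The following description of the cones is essentially that of \cite{C08}. We
write $Q_\infty$ for the Carnot group associated with $Q$.

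\begin{lemma}\label{lem:cone}
Let $R_k\to\infty$. The ultralimit of $(G,d/R_k)$, based at the identity, is
bilipschitz to a fibre product of $n$ trees over $Q_\infty$, with characters
$\alpha_i/\|\alpha_i\|$. The limit of $\delta_i/R_k$ is comparable to the
distance of the $i$-th tree coordinates. The constants depend only on $G$.
\end{lemma}

\begin{proof}
By \cite{P83}, the ultralimit of $(Q,d_Q/R_k)$ is $Q_\infty$, and
$\alpha_i/R_k$ converges to the corresponding character. For sequences $x,y$ in
$E_i$ of size $e^{O(R_k)}$, put
\[
\mu(x,y)=\min_\lambda\ \lim_k\frac{-\log|(x_k-y_k)_\lambda|}{\lambda R_k}
\in(-\infty,\infty].
\]
Then $\mu(x,z)\ge\min(\mu(x,y),\mu(y,z))$. Identifying $(x,t)$ with $(y,t)$
for $t\le\mu(x,y)$ gives an $\R$-tree $T_i$ with level $t$. For
$0\ne w\in E_{i,\lambda}$, the sequences $x_k+je^{-\lambda tR_k}w$,
$j\in\mathbb N$, define lines that split pairwise at $(x,t)$. By (F2), the
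limit of $\delta_i/R_k$ on points with coordinates $(x,t)$ and $(y,s)$ is
comparable to $|t-s|+\max(t-\mu(x,y),0)$, hence to their distance in $T_i$. Now
apply (F3) and rescale each tree. \qed
\end{proof}

\section{Bilipschitz maps between fibre products of trees}\label{sec:cones}

In this section $f:X\to X'$ is a $K$-bilipschitz homeomorphism between fibre
products. All statements concern arbitrary such maps, so they also apply to
inverses, ultrapowers and blow-ups.

\begin{theorem}\label{thm:split}
The Carnot groups $N$ and $N'$ are isomorphic, and $n=n'$. There are a
permutation $\pi$ and $K$-bilipschitz homeomorphisms $f_i:T_i\to T'_{\pi(i)}$
such that $f(z)_{\pi(i)}=f_i(z_i)$ for all $z\in X$.
\end{theorem}

We use Pansu's theorem \cite{P89a}: a Lipschitz map from an open subset of a
Carnot group to a Carnot group is differentiable almost everywhere, and its
differential is a graded homomorphism.

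\begin{lemma}\label{lem:base}
For every flat $\xi$, the differential of $\pr\circ f\circ\xi:N\to N'$ is an
isomorphism wherever it exists.
\end{lemma}

\begin{proof}
After a blow-up, $\pr\circ f\circ\xi$ equals the differential. Its kernel is
connected, and $f\circ\xi$ embeds it in a fibre of $\pr$, which is totally
disconnected. So the kernel is trivial. By symmetry, $\dim N=\dim N'$. \qed
\end{proof}

\subsection{Homogeneous systems of flats}

Let $\Xi$ be a nonempty set of lines in a tree, and let $I$ be a closed
interval with nonempty interior. We call $s$ a \emph{branching level} of
$\xi\in\Xi$ if infinitely many lines of $\Xi$ split pairwise at $\xi(s)$. The
set $\Xi$ is \emph{thick on $I$} if the branching levels of each $\xi\in\Xi$
are dense in $I$. It is \emph{fully thick on $I$} if they include all of $I$.

\begin{definition}
A \emph{homogeneous system} for $f$ consists of sets $\Xi_i$ of lines in $T_i$,
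fully thick on intervals $I_i$, such that $\tau=\pr\circ f\circ\xi$ is the same
map for all $\xi\in\prod\Xi_i$. Its \emph{domain} is
$P=\{a\in N:\alpha_i(a)\in\operatorname{int}I_i\text{ for all }i\}$, and its
\emph{level functions} are $g_j=\alpha'_j\circ\tau$.
\end{definition}

\begin{lemma}\label{lem:ramsey}
Suppose that finitely many sets of lines are given in each $T_i$. Assume that
each set is thick on some interval $I$, and that its lines have a common point
at level $\min I$. Then the ultrapower of each set has a subset that is fully
thick on the same interval, such that any choice of one of these subsets for
each $i$ is a homogeneous system for the ultrapower of $f$.
\end{lemma}

\begin{proof}
Consider finitely many finite rooted trees of given depths, and colour the
product of their sets of leaves with a given number of colours. If the
branching numbers are large enough, there are $k$-ary subtrees of full depth
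with monochromatic product. For one tree this is the pigeonhole principle,
applied from the leaves to the root. For several trees, colour each leaf of the
last tree by the colouring it induces on the product of the others, and use
induction.

Fix $k$. By thickness, each given set contains a family of lines arranged as
the leaves of an infinitely branching rooted tree of finite depth, whose
branching levels along every line are $1/k$-dense in $I\cap(-\infty,k]$. By the
Arzel\`a--Ascoli theorem, the restrictions of the maps $\pr\circ f\circ\xi$ to
the ball of radius $k$ fall into finitely many classes of diameter at most
$1/k$. Use these classes as colours, and apply the first paragraph to each of
the finitely many products in turn. This leaves $k$-ary subfamilies. The
ultralimits of sequences of lines from these subfamilies have the required
properties. \qed
\end{proof}

A \emph{region} is the preimage in $N$ of a nonempty open convex subset of $V$.
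All domains used below are nonempty, hence regions.

\begin{definition}
Let $g_1,\dots,g_{n'}$ be $K$-Lipschitz functions on a region $P$, and let
$\mathcal R$ be a set of pairs $(i,j)$. The family is \emph{$\mathcal
R$-separating} if there is $r_0>0$ such that, for all $a\in P$, $1\le i\le n$
and $0<r<r_0$, some $j$ with $(i,j)\in\mathcal R$ has the following property:
\begin{enumerate}
\item[(S)] Every path in $P$ from $a$ to $\{\alpha_i<\alpha_i(a)-r\}$ meets
$\{g_j\le g_j(a)-r/K\}$.
\end{enumerate}
It is \emph{separating} if this holds for some $\mathcal R$.
\end{definition}

The property passes to subregions. It also passes to blow-ups, because a path
violating (S) still does so after a small uniform change of $g_j$.

\begin{lemma}\label{lem:sep}
The level functions of a homogeneous system are separating on its domain.
\end{lemma}

\begin{proof}
If $\alpha_i(a)-r\notin I_i$, then (S) is vacuous. Otherwise take two flats of
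the system that differ only in their $i$-th lines, these splitting at level
$\alpha_i(a)-r$. Their points over $a$ are at distance $2r$, and both images
lie over $\tau(a)$. So for some $j$, the $j$-th coordinates of the images have
their meet at level at most $g_j(a)-r/K$. Lift a path as in (S) to both flats.
The two lifts end at the same point, so (P) gives (S). \qed
\end{proof}

Call $a\in P$ \emph{regular} if all $g_j$ are differentiable at $a$. Suppose
that $a$ is regular and that (S) holds for $(i,j)$ along a sequence $r\to0$.
Testing with the paths $a\exp(tw)$ gives $dg_j(a)w\le-1/K$ for all $w\in V$
with $\alpha_i(w)=-1$. This forces
\begin{equation}\label{eq:grad}
dg_j(a)\in[1/K,\infty)\,\alpha_i .
\end{equation}
Different $i$ therefore require different $j$. Homogeneous systems with
nonempty domain exist by Lemma~\ref{lem:ramsey}, so $n\le n'$. By symmetry,
$n=n'$. From now on we assume $n\ge1$, and all separating families have $n$
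members. The argument just given proves the following.

\begin{lemma}\label{lem:perm}
At each regular point $a$ of an $\mathcal R$-separating family there is a
permutation $\pi_a$ such that, for $j=\pi_a(i)$, we have
$(i,j)\in\mathcal R$, \eqref{eq:grad} holds, and (S) holds for all small $r$.
\end{lemma}

\subsection{The structure of separating families}

\begin{lemma}\label{lem:convex}
Let $g$ belong to a separating family on $P$. Every component $U$ of $\{g>t\}$
equals $\{a\in P:\alpha_i(a)>\inf_U\alpha_i\text{ for all }i\}$. In particular,
$g$ factors through $V$.
\end{lemma}

\begin{proof}
The set in the statement is connected and contains $U$. If it is larger, it
contains a point $a_0\in\partial U$, and $g(a_0)=t$. Choose a compact
path-connected set $Z\subset U$ with $\min_Z\alpha_i<\alpha_i(a_0)$ for all
$i$. Choose a ball $B\subset P$ around $a_0$ on which $g<\min_Zg$ and
$\alpha_i>\min_Z\alpha_i$ for all $i$.

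Let $\tilde g(a)$ be the supremum, over all paths in $P$ from $a$ to $Z$, of
the minimum of $g$ on the path. Then $\tilde g\le g$. Appending short
geodesics shows that $\tilde g$ is locally Lipschitz, and locally constant
where $\tilde g<g$. It is not constant on $B$, since $\tilde g(a_0)\le t$ and
$\tilde g>t$ on $U$. So there is a regular point $a\in B$ with
$d\tilde g(a)\ne0$, and there $\tilde g(a)=g(a)$. For small $r$ we can thus go
from $a$ to any point of $Z$ inside $\{g>g(a)-r/K\}$. Hence (S) fails for $g$
and every $i$, contrary to Lemma~\ref{lem:perm}. \qed
\end{proof}

\begin{proposition}\label{prop:ridge}
Each member of a separating family is a function of a single $\alpha_i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:convex}, and since paths lift from $V$ to $N$, we may assume
$N=V$. We use induction on the cardinality of $\mathcal R$.

\emph{Step 1: No $\mathcal R$-separating family on $V$ has a member
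$g_j=\min(\beta_+,\beta_-)$ with $\beta_\pm\in V^*$ linearly independent.}
Suppose otherwise. Put $\nu=\beta_--\beta_+$ and $V_\pm=\{\pm\nu>0\}$, so that
$g_j=\beta_\pm$ on $V_\pm$. By Lemma~\ref{lem:perm}, $\beta_-$ is a positive
multiple of some $\alpha_i$ with $(i,j)\in\mathcal R$. On a ball with closure
in $V_+$, (S) fails for this pair and all small $r$, because one can move along
$\ker\beta_+$. The induction hypothesis therefore applies on every such ball.
It follows that each $g_k$ is a function of a single character on $V_+$. The
same holds on $V_-$.

Now blow up at a point of $\ker\nu$. For almost every choice of this point,
each $g_k$ becomes, on each side, either linear or a function of $\nu$. The
function $g_j$ is unchanged. Let $J$ be the set of $k$ for which $g_k$ is a
positive multiple of $\beta_+$ on $\ker\nu$. For $k\in J$ we have
\[
g_k=c_k(\beta_++t_k^\pm\nu)\quad\text{on }V_\pm,\qquad c_k>0 .
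\]
By Lemma~\ref{lem:perm}, both $(t_k^+)_{k\in J}$ and $(t_k^-)_{k\in J}$ list,
without repetition, the numbers $t$ for which $\beta_++t\nu$ is a positive
multiple of one of $\alpha_1,\dots,\alpha_n$. So the two lists have the same
sum. The set $\{g_k>0\}$ is connected, hence convex by Lemma~\ref{lem:convex}.
This means $t_k^+\le t_k^-$. But $t_j^+=0$ and $t_j^-=1$, a contradiction.

\emph{Step 2: Almost all superlevel sets have no corners.} Let $g$ belong to an
$\mathcal R$-separating family on a bounded region $P$. Fix $z\in P$. For
$t<g(z)$, let $U_t$ be the component of $\{g>t\}$ containing $z$, and put
$s_i(t)=\inf_{U_t}\alpha_i$. These functions are nondecreasing. Let $t$ be a
point where they are all differentiable, let $a\in P\cap\partial U_t$, and put
$I=\{i:\alpha_i(a)=s_i(t)\}$. For $t'$ slightly below $t$, the set $U_{t'}$
contains the open ball of radius $(t-t')/K$ around $a$. Hence $s_i'(t)\ge1/K$
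for $i\in I$. We claim that the blow-up of $g$ at $a$ is
\[
\ell=\min_{i\in I}\ \alpha_i/s_i'(t).
\]
By Lemma~\ref{lem:convex}, for small $\varepsilon>0$ the point $a+\varepsilon
y$ lies in $U_{t+\varepsilon c}$ if $\ell(y)>c$, and outside it if
$\ell(y)<c$. Given $x$, move it slightly along $z-a$ to obtain points $x_\pm$
with $\ell(x_-)<\ell(x)<\ell(x_+)$. The segment joining $a+\varepsilon x_\pm$
meets the boundary of $U_{t+\varepsilon\ell(x)}$, where
$g=t+\varepsilon\ell(x)$. Since $g$ is Lipschitz, the claim follows.

The $\alpha_i$ with $i\in I$ are positive at $z-a$, so they are pairwise
linearly independent. If $|I|\ge2$, a second blow-up would contradict Step 1.
Thus $|I|=1$ at every point of $P\cap\partial U_t$. Consequently
$P\cap\partial U_t$ is a union of full \emph{sections} $P\cap\{\alpha_i=s\}$.
Letting $z$ run through a countable dense set, we obtain this for all
components of $\{g>t\}$, for all $t$ outside a null set.

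\emph{Step 3: Conclusion.} Take a ball $B\subset P$ so small that any two
non-parallel sections meeting $B$ intersect in $P$. The sections from Step 2
that belong to different $t$ are disjoint, and $g$ is not constant on $B$. So
all of them that meet $B$ are parallel to one hyperplane $\ker\alpha_i$. A
segment in $B$ parallel to this hyperplane cannot cross such a section, so $g$
is constant on it. Hence $g$ is locally a function of one $\alpha_i$. This
character is determined up to sign, since $g$ is nowhere locally constant. By
convexity of $P$ the conclusion is global, and unbounded regions follow by
exhaustion. \qed
\end{proof}

\subsection{Excluding folds}

Fix a homogeneous system with domain $P$. An \emph{$(i,s)$-pair over $a$}
consists of the points over $a$ of two flats of the system that differ only in
their $i$-th lines, these splitting at level $s$. Its \emph{$j$-meet} is the
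meet of the $j$-th coordinates of its two images under $f$. We call $s$
\emph{generic} for $i$ if $\{\alpha_i=s\}$ contains a regular point of $P$.
Almost every $s\in\alpha_i(P)$ is generic.

\begin{lemma}\label{lem:meet}
Let $g_j=\psi\circ\alpha_i$ on $\overline P$, and let $a\in\overline P$.
Suppose that $s<\alpha_i(a)$ is generic for $i$ and that $\psi>\psi(s)$ on
$(s,\alpha_i(a)]$. Then the $j$-meet of every $(i,s)$-pair over $a$ has level
$\psi(s)$.
\end{lemma}

\begin{proof}
Take a regular point $a_0$ with $\alpha_i(a_0)=s$. By Lemma~\ref{lem:perm},
$\psi'(s)\ne0$. Hence $\psi'(s)>0$ and $j=\pi_{a_0}(i)$. Move the pair along
its flats to $a_\varepsilon=a_0\exp(\varepsilon v_i)$. For some $k$, its
$k$-meet now lies between $\varepsilon/K$ and $K\varepsilon$ below level
$g_k(a_\varepsilon)$. As in Lemma~\ref{lem:sep}, (S) holds for $(i,k)$ at
$a_\varepsilon$ with $r=\varepsilon$. The argument for \eqref{eq:grad}, using
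differentiability at $a_0$, shows that $k=j$ for small $\varepsilon$.

On $[s+\varepsilon,\alpha_i(a)]$ we have
$\psi\ge\psi(s+\varepsilon)-o(\varepsilon)$. Move the pair back to $a$ along a
path in $\overline P$ on which $\alpha_i$ is monotone. By (P), its $j$-meet
does not change. The level of this meet is thus $\psi(s)+O(\varepsilon)$ for
all small $\varepsilon$. \qed
\end{proof}

\begin{remark}\label{rem:first}
Suppose that $\psi(s_0)<\psi(\alpha_i(a))$ for some $s_0<\alpha_i(a)$. For $u$
between these two values, let $s$ be the largest number below $\alpha_i(a)$
with $\psi(s)=u$. Lipschitz functions preserve null sets, so for almost every
$u$ this $s$ satisfies the assumptions of the lemma.
\end{remark}

The next proof uses the surjectivity of $f$ in an essential way.

\begin{proposition}\label{prop:fold}
For every homogeneous system there is a permutation $\pi$ such that
$g_{\pi(i)}=\psi_i\circ\alpha_i$ on $\overline P$, with $\psi_i'\ge1/K$ almost
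everywhere.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ridge} and Lemma~\ref{lem:perm}, it suffices to rule
out that $g_1=\psi\circ\alpha_1$ with $\psi$ not monotone. In that case
$-\alpha_1$ is also one of the characters, say $\alpha_2$. Exactly one further
level function, say $g_2$, depends on $\alpha_1$, and Lemma~\ref{lem:base}
gives $\alpha'_2=-\alpha'_1$. After exchanging $g_1$ and $g_2$ if necessary,
$\psi$ has a local maximum. On the corresponding level set of $\alpha_1$,
choose a point of $P$ where all $g_j$ with $j\ge3$ are differentiable. Blow up
$f$ and the system at a point over it. After renumbering, we obtain a
homogeneous system with all $I_i=\R$, with $\tau(1)=1$, and with
\[
g_1=-g_2=\psi\circ\alpha_1,\qquad\psi\le0=\psi(0),\qquad
g_j=c_j\alpha_j\quad(j\ge3,\ c_j>0).
\]

Let $Y$ be the union of its flats. Along a path in $Y$ one can change the
$l$-th line wherever $\alpha_l$ is sufficiently negative. For $j\ge3$, two
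points of $Y$ with the same coordinate $z_j$ can therefore be joined in $Y$
within $\{\alpha_j\ge b(z_j)\}$. By (P), $f(z)_j=f_j(z_j)$ for some map $f_j$.
Similarly, two points with the same $(z_1,z_2)$ can be joined with $\alpha_1$
constant. Finally, $Y$ is path-connected and $g_2\ge0$. Hence, for points of
$Y$ over $a\in\ker\alpha_1$,
\begin{equation}\label{eq:fold}
f(a,x,y,z_3,\dots,z_n)=\big(\tau(a),\,w(x,y),\,o,\,f_3(z_3),\dots,f_n(z_n)\big)
\end{equation}
for some map $w$ and a fixed point $o\in T_2'$ of level $0$.

Since $\psi'\neq0$ almost everywhere, there is $r\in(0,1)$ such that $\psi$
takes the value $-r$ on $(-\infty,0)$. Fix $x_0$, and choose $y_1\ne y_2$ so
close that $w(x_0,y_1)$ and $w(x_0,y_2)$ have a common ancestor $c$ at level
$-r$. Consider the following sets of lines:
\begin{itemize}
\item in $T_1'$, for $l=1,2$, the lines through $c$ and through one of the
points $w(x,y_l)$;
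\item in $T_2'$, the lines through $o$;
\item in $T_j'$, $j\ge3$, the images under $f_j$ of lines of $\Xi_j$ that pass
through a fixed image point of level $-1$.
\end{itemize}
They are thick on $[-r,0]$, $[0,\infty)$ and $[-1,\infty)$, respectively. For
the first and third sets this follows from Lemma~\ref{lem:meet} and
Remark~\ref{rem:first}.

Apply Lemma~\ref{lem:ramsey} to $f^{-1}$. After passing to the ultrapower,
where \eqref{eq:fold} remains valid, we obtain two homogeneous systems for
$f^{-1}$, indexed by $l$. They differ only in the first tree, and both have the
domain
\[
P'=\{-r<\alpha_1'<0,\ \alpha_j'>-1\text{ for }j\ge3\}.
\]
Let $\gamma$ be the second level function of the $l$-th system. By
\eqref{eq:fold}, $\gamma$ vanishes on $\tau(\ker\alpha_1)$. So $\gamma$ cannot
be a function of $\alpha_j'$ with $j\ge3$, as it would then vanish on an open
subset of $P'$. Proposition~\ref{prop:ridge} gives
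$\gamma=\chi\circ\alpha_1'$, with $\chi(0)=0$.

If $\chi$ took a negative value on $[-r,0]$, Lemma~\ref{lem:meet} and
Remark~\ref{rem:first} would give a pair over the identity whose preimages have
different second coordinates. By \eqref{eq:fold}, both coordinates equal $y_l$.
Hence $\gamma\ge0$ on $\overline{P'}$.

Now lift the path $\exp(-tv_1')$, $0\le t\le r$, to a flat of each system,
using the same lines in $T_2',\dots,T_n'$. Both lifts end at the same point
$z'$, whose first coordinate is $c$. By (P), the ancestor of $f^{-1}(z')_2$ at
level $0$ equals both $y_1$ and $y_2$. This is a contradiction. \qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

So far we control $f$ only on selected flats. To reach all points, we use the
fact that meets are stable under small perturbations.

\emph{Step 1: Boxes.} A \emph{box} is a tuple $c\in\prod T_i$, with levels
$s_i=b(c_i)$. We call it \emph{$r$-wide} if for each $l$ there is $a^l\in N$
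with
\[
\alpha_l(a^l)=s_l,\qquad\alpha_i(a^l)\ge s_i+r\quad(i\ne l),
\]
and \emph{wide} if this holds for some $r>0$. Then
$P_c=\{\alpha_i>s_i\text{ for all }i\}$ satisfies
$\alpha_i(P_c)\supset(s_i,s_i+r)$. The level vectors of wide boxes form an open
convex cone. This cone contains $(-1,\dots,-1)$, as one sees from
$a^l=\exp(-v_l)$, and it is invariant under adding $(\alpha_i(a))_i$. So for
$z\in X$ and $t>0$, the box $c(z,t)$ of ancestors of the $z_i$ at distance $t$
is wide.

Any two wide boxes are joined by a path of wide boxes. Indeed, lower both in
the direction $(-1,\dots,-1)$ until their entries lie on common rays, and then
interpolate the levels linearly. If the two boxes have the same $i$-th entry,
use the direction $(\alpha_k(v_i)-1)_k$ instead. The resulting path keeps that
entry fixed.

\emph{Step 2: Choice of systems.} Fix a finite set $A\subset X$ and $t>0$. For
all $z,\tilde z\in A$, choose a path of wide boxes from $c(z,t)$ to
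$c(\tilde z,t)$. For each $i$ with $z_i=\tilde z_i$, choose also one with
constant $i$-th entry. All boxes on these paths are $2r$-wide for some
$r\le t$.

By Farkas' lemma there is $M\ge1$ with the following property. Whenever
$\alpha_i\notin\R_{\ge0}\alpha_k+\R_{\ge0}\alpha_l$, there is $w\in V$ with
\begin{equation}\label{eq:farkas}
|w|\le M,\qquad\alpha_i(w)=-1,\qquad\alpha_k(w)\ge0,\qquad\alpha_l(w)\ge0 .
\end{equation}
Put $\delta=r/(4M)$ and fix $0<\varepsilon<\delta/K^2$. Replace each path by a
finite chain of $r$-wide boxes, in which consecutive boxes differ in one entry
and by at most $\varepsilon$. Constant entries are kept constant.

For each entry $c_i$ that occurs, the lines through $c_i$ are thick on
$[s_i,\infty)$. Apply Lemma~\ref{lem:ramsey} and pass to the ultrapower. Each
box $c$ of our chains now has a homogeneous system with domain $P_c$, and a
permutation $\pi_c$ from Proposition~\ref{prop:fold}.

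For each entry $c_i$, fix two of its selected lines that split at a level
$s\in(s_i,s_i+r/2)$, where $s$ is generic for all our boxes with this entry.
Let $m_i(c)$ be the $\pi_c(i)$-meet of an $(i,s)$-pair formed with these two
lines, over a point of $\overline{P_c}\cap\{\alpha_i>s\}$. By
Lemma~\ref{lem:meet} and (P), it does not change when the pair moves within
this set. It does not depend on the other lines either, because the $l$-th line
can be changed at $a^l$. For $c=c(z,t)$, the pair over $\pr(z)$ lies within
distance $2t$ of $z$. Hence
\begin{equation}\label{eq:near}
d\big(m_i(c(z,t)),\,f(z)_{\pi_c(i)}\big)\le2Kt .
\end{equation}

\emph{Step 3: Consecutive boxes.} Let $c$ and $c^*$ be consecutive boxes that
differ in the entry $l$. We show that $\pi_c=\pi_{c^*}$, and that
$m_i(c)=m_i(c^*)$ for $i\ne l$.

Put $a=a^l$ and $a^*=a\exp((s_l^*-s_l)v_l)\in\overline{P_{c^*}}$. Let $i\ne l$
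and $j=\pi_c(i)$. Consider an $(i,s)$-pair of $c$ over $a$, with $s$ generic
and $\alpha_i(a)-s\ge\delta$. The $j$-th coordinates of its images lie at least
$\delta/K$ above their meet. The same lines in the trees other than $T_l$
define an $(i,s)$-pair of $c^*$ over $a^*$, at distance at most $\varepsilon$
from the first pair. Since $K\varepsilon<\delta/K$, the second pair has the
same $j$-meet, and the $j$-th coordinates of its images lie strictly above it.

First choose $s$ with $\alpha_i(a)-s\in[\delta,2\delta]$, and put
$k=\kappa(i)$, where $\kappa=\pi_{c^*}^{-1}\pi_c$. Suppose that a vector $w$ as
in \eqref{eq:farkas} exists. The path $a^*\exp(uw)$, $u\ge0$, stays in
$\overline{P_{c^*}}$ until it reaches $\{\alpha_i=s\}$, where the two points of
the pair coincide. The $j$-th level function of $c^*$ is nondecreasing along
this path, which contradicts (P). Therefore
$\alpha_i\in\R_{\ge0}\alpha_{\kappa(i)}+\R_{\ge0}\alpha_l$ for all $i\ne l$.

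It follows that $\kappa(l)=l$, and that the angle between $\alpha_i$ and
$\alpha_l$ is at most the angle between $\alpha_{\kappa(i)}$ and $\alpha_l$,
with equality only if $\kappa(i)=i$. Summing over $i$ shows that $\kappa$ is
the identity. Applying the comparison of the two pairs to the lines fixed in
Step 2 now gives $m_i(c)=m_i(c^*)$.

\emph{Step 4: Conclusion.} By Step 3 and \eqref{eq:near}, there is a
permutation $\pi$ such that
$d(f(z)_{\pi(i)},f(\tilde z)_{\pi(i)})\le4Kt$ whenever $z,\tilde z\in A$ and
$z_i=\tilde z_i$. There are finitely many permutations, so one of them works
for all $A$ and $t$. Hence $f(z)_{\pi(i)}=f_i(z_i)$ for suitable maps $f_i$.
Moving in a flat in the direction $v_i$ shows that $f_i$ is $K$-Lipschitz on
every line, hence on $T_i$. The same holds for $f^{-1}$. No tree coordinate of
$X$ is a function of another one, so the permutation and tree maps obtained for
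$f^{-1}$ are the inverses of those for $f$. \qed

\section{From quasi-isometries to maps of ellipsoids}\label{sec:ell}

Let $G,G'\in\mathscr C$ be quasi-isometric. By Lemma~\ref{lem:cone} and
Theorem~\ref{thm:split}, $Q_\infty\cong Q'_\infty$ and $n=n'$. We assume
$n\ge1$.

\subsection{A compact space of quasi-isometries}

For $F:G\to G'$ and $g\in G$, put $F_g(h)=F(g)^{-1}F(gh)$. This defines a right
action of $G$ on the maps that fix the identity.

\begin{lemma}\label{lem:hull}
After renumbering the blocks of $G'$, there is a compact minimal $G$-invariant
set $\Omega$ of Lipschitz quasi-isometries $G\to G'$, with uniform constants,
such that the following holds for all $F\in\Omega$, all $i$ and all $g,h\in G$.
\begin{enumerate}
\item[(a)] For a constant $C$ and every $\varepsilon>0$,
\[
\begin{split}
C^{-1}\delta_i(g,h)-\varepsilon d(g,h)-C_\varepsilon
&\le\delta_i'(F(g),F(h))\\
&\le C\delta_i(g,h)+\varepsilon d(g,h)+C_\varepsilon .
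\end{split}
\]
\item[(b)] $\alpha_i'(F(ga^i_t))-\alpha_i'(F(g))\ge ct-C$ for $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G'$ is contractible and homogeneous, there is a Lipschitz
quasi-isometry $F^0:G\to G'$. Indeed, restrict any quasi-isometry to a net,
and extend it over the skeleta of the nerve of a covering by balls. Let
$\Omega_0$ be the closure of $\{F^0_g:g\in G\}$ under locally uniform
convergence. It is compact and connected. Any sequences $F_k\in\Omega_0$ and
$R_k\to\infty$ give a bilipschitz map of cones, with a uniform constant, to
which Theorem~\ref{thm:split} applies.

Fix a unit vector $w\in E_i$. In a cone, the limit of $(e^{R_k}w,1)$ differs
from the base point exactly in the $i$-th tree. Hence there is $R_0$ such that,
for $F\in\Omega_0$ and $R\ge R_0$, a unique index $j$ maximizes
$\delta'_j(1,F(e^Rw,1))$. Along any sequence this index converges to the value
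$\pi(i)$ for the cone map. It is locally constant on the connected space
$\Omega_0\times[R_0,\infty)$. So all cone maps have the same permutation, which
we take to be the identity. If (a) failed for some $\varepsilon$, rescaling a
sequence of counterexamples by $d(g,h)$ would contradict the bilipschitz bound
for $f_i$.

For (b), note that $f_i$ maps a line to an arc, along which the level first
decreases and then increases; either part may be absent. Put
$\Delta(F)=\alpha_i'(F(a_R^i))$. Passing to cones again, we find $c>0$ and a
large $R$ such that every $F\in\Omega_0$ satisfies
\[
\Delta(F)\le-cR\qquad\text{or}\qquad\Delta(F_{a^i_R})\ge cR .
\]
Since $G$ is amenable, $\Omega_0$ carries an invariant probability measure
$\mu$. By invariance, $\mu\{\Delta>-cR\}\le\mu\{\Delta\ge cR\}$. Hence
$|\Delta|\ge cR$ on the support of $\mu$, for each $i$.

Let $\Omega$ be a minimal closed invariant subset of the support. It is
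connected, so $\Delta$ has constant sign on it. Suppose that the sign is
negative. Then for a cone map of some $F\in\Omega$, the level would decrease
along the image of each line constructed in Lemma~\ref{lem:cone}. Two such
lines that split at a point would be mapped, above that point, into the same
descending ray. This contradicts the injectivity of $f_i$. So $\Delta\ge cR$ on
$\Omega$, and (b) follows by iteration. \qed
\end{proof}

\subsection{Boundary maps}

\begin{definition}
A homeomorphism $\phi=\phi_1\times\dots\times\phi_n:E\to E'$, with
$\phi_i:E_i\to E_i'$, is \emph{adapted to $(H,H')$} if there is a compact set
$\mathcal K$ of such homeomorphisms with the following property. For all
$x\in E$ and $h\in H$ there is $h'\in H'$ such that
\begin{equation}\label{eq:adapted}
\big[\,y\mapsto h'^{-1}(\phi(x+hy)-\phi(x))\,\big]\in\mathcal K ,
\end{equation}
and for all $x\in E$ and $h'\in H'$ there is $h\in H$ with the same property.
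\end{definition}

Here we use the compact-open topology. Inversion of homeomorphisms of Euclidean
spaces is continuous in this topology, so $\phi^{-1}$ is adapted to $(H',H)$.
Condition \eqref{eq:adapted} implies
\begin{equation}\label{eq:sandwich}
\phi_i(x_i)+c\,h_i'B_i'\ \subset\ \phi_i(x_i+h_iB_i)\ \subset\
\phi_i(x_i)+C\,h_i'B_i' .
\end{equation}

\begin{lemma}\label{lem:bdry}
Write $F\in\Omega$ as $F=(\sigma,\tau)$, with $\sigma:G\to E'$ and
$\tau:G\to Q'$. The limits
\[
\phi^F_i(x_i)=\lim_{t\to\infty}\sigma(x,qa^i_t)_i
\]
exist and depend only on $x_i$. They define a homeomorphism $\phi^F$ that is
adapted to $(H,H')$ and depends continuously on $F$. In \eqref{eq:adapted} one
can take $h=\rho(q)$ and $h'=\rho'(\tau(x,q))$.
\end{lemma}

\begin{proof}
Let $g=(x,q)$ and $a_t=a_t^i$. By Lemma~\ref{lem:hull}(b) and (F2),
\[
\|\rho'(\tau(g)^{-1}\tau(ga_t))_i\|\le Ce^{-ct}\qquad(t\ge0).
\]
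Since $F$ is Lipschitz, the increments of $\sigma(ga_t)_i$ on $[k,k+1]$ lie in
$C\rho'(\tau(ga_k))B_i'$. So the limit $\Lambda(g)$ exists, locally uniformly
in $(F,g)$, and
\begin{equation}\label{eq:morse}
|\rho'(\tau(g))^{-1}(\Lambda(g)-\sigma(g)_i)|\le C .
\end{equation}

Let $g^*=(x^*,q^*)$. If $x_i=x_i^*$, then $\delta_i(ga_t,g^*a_t)$ is constant
and $d(ga_t,g^*a_t)=O(t)$. By Lemma~\ref{lem:hull}(a), the images have
$\delta_i'$-distance $o(t)$. Thus
$|\sigma(ga_t)_i-\sigma(g^*a_t)_i|\le e^{-ct+o(t)}$, and
$\Lambda(g)=\Lambda(g^*)$.

Conversely, suppose that $x_i\ne x_i^*$ but $\Lambda(g)=\Lambda(g^*)$. For
large $t$, choose $0\le t^*=O(t)$ with
$\alpha_i'(F(ga_t))=\alpha_i'(F(g^*a_{t^*}))$. By \eqref{eq:morse} and (F2),
these two images have $\delta_i'$-distance $O(\log t)$. But
$\delta_i(ga_t,g^*a_{t^*})\ge ct$ for large $t$, which contradicts
Lemma~\ref{lem:hull}(a).

So $\phi_i^F$ is well defined, continuous and injective. Invariance of domain
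gives $\dim E_i\le\dim E_i'$. By symmetry $\dim E=\dim E'$, so equality holds
for each $i$ and $\phi_i^F$ is open. The definitions give
\begin{equation}\label{eq:equiv}
\phi^{F_g}(y)=\rho'(\tau(g))^{-1}\big(\phi^F(x+\rho(q)y)-\sigma(g)\big).
\end{equation}
By compactness of $\Omega$, the distance from $\phi^F_i(0)$ to
$\phi^F_i(\partial B_i)$ has a positive lower bound. Together with
\eqref{eq:equiv}, this gives \eqref{eq:sandwich}. Taking $q=a_{-t}$ and
$t\to\infty$ shows that $\phi_i^F$ is onto. The first half of adaptedness now
follows from \eqref{eq:equiv}.

Finally, let $x\in E$ and $q'\in Q'$. There is $g=(y,q)$ with $F(g)$ at bounded
distance from $(\phi^F(x),q')$. By \eqref{eq:equiv}, the vector
$\phi^{F_g}(\rho(q)^{-1}(x-y))$ is bounded. The inverses of the maps
$\phi^{F_g}$ lie in a compact family, so $\rho(q)^{-1}(x-y)$ is bounded too.
Hence $\tau(x,q)$ is at bounded distance from $q'$. After enlarging $\mathcal
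K$, this gives the second half. \qed
\end{proof}

\subsection{Preservation of volume}

\begin{lemma}\label{lem:vol}
If $\dim E_i\ge2$, then for every $F\in\Omega$ the map $\phi_i^F$ multiplies
Lebesgue measure by a constant.
\end{lemma}

\begin{proof}
We work in one block and drop the index $i$. Put $A_t=\rho(a_t)$,
$\nu(S)=|\phi(S)|$ and $J_t(x)=\nu(x+A_tB)/|A_tB|$. By \eqref{eq:sandwich},
\[
e^{-\alpha'(\tau(x,a_t))}\asymp e^{-t}J_t(x).
\]
Let $\lambda$ and $\lambda'$ be the smallest exponents of the two blocks.
Choose a unit vector $w$ with $A_tw=e^{-\lambda t}w$. For $x\in2B$ and $t\ge1$,
(F2) and Lemma~\ref{lem:hull}(b) give
\[
\operatorname{diam}\phi(x+A_tB)\le Ct^me^{-\lambda't}J_t(x)^{\lambda'} .
\]
For $x\in B$ we have $|\phi(x+w)-\phi(x)|\ge c$. Divide the segment $[x,x+w]$
into $\lceil e^{\lambda t}\rceil$ equal parts, add up the diameters of their
images, and integrate over $x\in B$. This gives
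\begin{equation}\label{eq:lv}
c\le t^me^{(\lambda-\lambda')t}\int_{2B}J_t(x)^{\lambda'}\,dx .
\end{equation}
By Fubini's theorem, $\int_{2B}J_t\le C$. Since $\lambda'\le1$, we conclude
that $\lambda\ge\lambda'$. This holds for every block, of any dimension. By
symmetry, the sums of the smallest exponents over all blocks agree for $G$ and
$G'$. Hence $\lambda=\lambda'$. If the block has dimension at least two, then
$\lambda<1$ by \eqref{eq:sum}.

Put $\Sigma_t=\int_t^\infty A_sA_s^T\,ds$, so that
$\Sigma_{t+k}=A_k\Sigma_tA_k^T$. Let $\gamma_\Sigma$ be the centred Gaussian
density with covariance $\Sigma$, and put $p_t=\nu*\gamma_{\Sigma_t}$. By
\eqref{eq:morse} and (F3), $|\phi(x)|\le C(1+|x|)^m$ uniformly on $\Omega$.
Since $p_t(x)=\int\gamma_{\Sigma_t}(x-\phi^{-1}(z))\,dz$, dominated convergence
shows that
\[
\Theta(F)=\frac{(p_1^\lambda*\gamma_{\Sigma_0-\Sigma_1})(0)}{p_0(0)^\lambda}
\]
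is continuous on $\Omega$. By Jensen's inequality $\Theta\le1$, with equality
only if $p_1$ is constant. In that case, taking Fourier transforms shows that
$\nu$ is a multiple of Lebesgue measure.

Suppose that this happens for no $F\in\Omega$. Then $\Theta\le\vartheta<1$ on
$\Omega$. Applying this to $F_g$ with $g=(x,a_k)$ gives
$p_{k+1}^\lambda*\gamma_{\Sigma_k-\Sigma_{k+1}}\le\vartheta p_k^\lambda$
everywhere. Since $J_k\le Cp_k$, iteration yields
\[
\int_{2B}J_k^\lambda\le C(p_k^\lambda*\gamma_{\Sigma_0-\Sigma_k})(0)
\le C\vartheta^k\qquad(k\ge1),
\]
contrary to \eqref{eq:lv}. So the set of $F$ for which $\nu$ is a multiple of
Lebesgue measure is nonempty. It is closed and invariant, and therefore equals
$\Omega$. \qed
\end{proof}

\section{Recovering the action from the quasi-isometry class}\label{sec:main}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $G=E\rtimes_\rho Q$ and $G'=E'\rtimes_{\rho'}Q'$ be completely solvable Lie
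groups with abelian exponential radicals $E$ and $E'$. If $G$ and $G'$ are
quasi-isometric, then $Q_\infty\cong Q'_\infty$, and there is a linear
isomorphism $L:E\to E'$ with
\[
L\rho(Q)L^{-1}=\rho'(Q').
\]
\end{theorem}

\begin{corollary}\label{cor:iso}
Let $G,G'\in\mathscr C$. Assume that $G$ has trivial centre, or that $Q$ is
abelian. Then $G$ and $G'$ are quasi-isometric if and only if they are
isomorphic.
\end{corollary}

\begin{proof}
Suppose that they are quasi-isometric. A nontrivial normal subgroup of $Q$
meets the centre of $Q$ nontrivially. So if $G$ has trivial centre, $\rho$ is
faithful. Then $\dim Q'=\dim Q=\dim H'$, so $\rho'$ is faithful by (F1), and
$G\cong E\rtimes H\cong E'\rtimes H'\cong G'$. If $Q$ is abelian, so is $Q'$.
Both groups are then isomorphic to $(E\rtimes H)\times\R^{\dim Q-\dim H}$. \qed
\end{proof}

\begin{remark}\label{rem:zyg}
The following example shows what the proof has to accommodate. Let $H$ be the
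matrix group in \eqref{eq:ex}, and let $u:\R\to\R$ be continuous with
$|u(s+t)+u(s-t)-2u(s)|\le C|t|$. On an interval of length $a$, such a Zygmund
function is within $O(a)$ of an affine function. Consequently
\[
(x_1,x_2,a,b)\mapsto\big(x_1+u(x_2),\,x_2,\,a,\,b+u(x_2+a)-u(x_2)\big)
\]
is a quasi-isometry of $\R^2\rtimes H$. Its boundary map $(x_1+u(x_2),x_2)$ can
be nowhere differentiable, and its $H$-component can be unbounded on every
coset of $\R^2$. We shall see that such oscillation is confined to a subgroup
$I+\mathfrak z$ with $\mathfrak z^2=0$. This subgroup is convex, so the
oscillation can be averaged out.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}

By Section~\ref{sec:ell}, there is a homeomorphism $\phi$ adapted to $(H,H')$
that multiplies Lebesgue measure by a constant on every block of dimension at
least two. It remains to show that $H$ and $H'$ are conjugate. Note that the
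restriction of $\phi$ to a sum of blocks is adapted to the restrictions of $H$
and $H'$.

\begin{lemma}\label{lem:wild}
Suppose that $\dim E_i=1$ and that $\phi_i$ is not bilipschitz. Then $H$
contains every map that is a positive scalar on $E_i$ and the identity on the
other blocks. The same holds for $H'$ and $E_i'$.
\end{lemma}

\begin{proof}
Suppose that intervals of equal length always have images of comparable length.
Then $\ell(r)=|\phi_i([0,r])|$ satisfies $\ell(kr)\asymp k\ell(r)$ for
$k\in\mathbb N$. This gives $\ell(r)\asymp r$, so $\phi_i$ is bilipschitz.

Hence there are $x,y\in E_i$ and $h\in H$ for which the images of $x+hB_i$ and
$y+hB_i$ have arbitrarily large length ratio. Let $h',k'\in H'$ correspond to
$(x,h)$ and $(y,h)$. By \eqref{eq:sandwich}, $h'^{-1}k'$ and its inverse stay
bounded on all other blocks, but not on $E_i'$. By (F1), the restriction of
$H'$ to the other blocks has a nontrivial connected kernel. This proves the
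claim for $H'$. For $H$, apply it to $\phi^{-1}$. \qed
\end{proof}

The blocks in Lemma~\ref{lem:wild} split off as direct factors of both $H$ and
$H'$, and we discard them. Now each $\phi_i$ changes Lebesgue measure by a
bounded factor. These hypotheses also hold for $\phi^{-1}$, which justifies the
appeals to symmetry below.

By \eqref{eq:sandwich}, $\alpha_i'(h')-\alpha_i(h)$ is bounded whenever
\eqref{eq:adapted} holds. The linear subspaces
$\{(\alpha_i(h))_i:h\in H\}$ and $\{(\alpha_i'(h'))_i:h'\in H'\}$ of $\R^n$ are
therefore at finite Hausdorff distance, hence equal. After enlarging $\mathcal
K$, we can choose $h'=\tau(x,h)\in H'$ in \eqref{eq:adapted} such that
\begin{equation}\label{eq:height}
\alpha_i'(\tau(x,h))=\alpha_i(h)\qquad\text{for all }i .
\end{equation}
By compactness of $\mathcal K$, the values of $\tau$ at points of $E\rtimes H$
at distance at most one are at bounded distance. So (F3) gives
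\begin{equation}\label{eq:lip}
|\tau(x,h)^{-1}\tau(y,k)|\le
C\big(1+|h^{-1}k|+\log(1+|h^{-1}(y-x)|)\big).
\end{equation}

\emph{In the next two lemmas we restrict to one block and drop its index.} We
write $a_t$ for the image of $a^i_t$ in $H$. For $\eta\in C_c^\infty(E)$, put
\[
\Phi_\eta(x)=\int\phi(x+z)\eta(z)\,dz,\qquad
D_\eta=d\Phi_\eta(0)\in\operatorname{Hom}(E,E').
\]
Thus $D_\eta$ is the distributional derivative of $\phi$, tested against
$\eta$. A \emph{density} is a nonnegative $\eta\in C_c^\infty(E)$ with integral
one.

For $\zeta$ supported in $B$, put
$\zeta_{y,h}(z)=(\det h)^{-1}\zeta(h^{-1}(z-y))$. A change of variables and
\eqref{eq:adapted} give
\begin{equation}\label{eq:local}
D_{\zeta_{y,h}}=\tau(y,h)\,\beta\,h^{-1},\qquad\|\beta\|\le C\|\zeta\|_{C^1}.
\end{equation}
Fix a density $\theta$ supported in $B$. Every $\eta$ equals
$\int\eta\,\theta_{y,h}\,dy$, and $\eta\,\theta_{y,h}=\zeta_{y,h}$ for
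$\zeta=\eta(y+h\,\cdot)\theta$. Hence, \emph{whenever $\|h\|\le1$},
\begin{equation}\label{eq:mean}
D_\eta=\int_{\operatorname{supp}\eta+B}\tau(y,h)\,\beta(y)\,h^{-1}\,dy,
\qquad\|\beta(y)\|\le C\|\eta\|_{C^1}.
\end{equation}

\begin{lemma}\label{lem:deriv}
\begin{enumerate}
\item[(a)] For each $\eta$, $\|d\Phi_\eta(x)\|=O(\log^m(2+|x|))$.
\item[(b)] There is $c>0$ such that every density has a translate $\eta$ with
$|\det D_\eta|\ge c$.
\item[(c)] $E$ and $E'$ have the same exponents, with the same multiplicities,
and $D_\eta E_\lambda\subset\bigoplus_{\mu\le\lambda}E'_\mu$ for all $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:height}, $\tau(x,I)$ is unipotent. By \eqref{eq:lip} and (F2), its
norm is $O(\log^m(2+|x|))$. Part (a) follows from \eqref{eq:mean} with $h=I$.
For a density $\eta$, \eqref{eq:adapted} gives the same bound for
$|\Phi_\eta(x)-\phi(x)|$.

For (b), let $h=a_{-t}$ and $h'=\tau(0,h)$, with $t\to\infty$. Then
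$\|h'^{-1}\|$ decays exponentially, while $|\Phi_\eta-\phi|=O(t^m)$ on $hB$. So
on $B$, the map $y\mapsto h'^{-1}(\Phi_\eta(hy)-\phi(0))$ is uniformly within
$o(1)$ of a member of $\mathcal K$ that fixes $0$. By the Brouwer degree, for
large $t$ its image contains a ball whose radius depends only on $\mathcal K$.
Its Jacobian therefore has modulus at least $c$ at some point. Since
$\det h'=\det h$, this proves (b).

For (c), use \eqref{eq:mean} with $h=a_t$ and $t\to\infty$. By
\eqref{eq:height}, \eqref{eq:lip} and (F2), the component $E_\lambda\to E'_\mu$
of $D_\eta$ is $O(t^me^{(\lambda-\mu)t})$. So it vanishes for $\mu>\lambda$.
Some $D_\eta$ is invertible by (b). Hence the $k$-th smallest exponent of $E'$
is at most the $k$-th smallest exponent of $E$, for every $k$. By
\eqref{eq:sum} they are equal. \qed
\end{proof}

Let $\overline D_\eta$ be the sum of the diagonal components
$E_\lambda\to E'_\lambda$ of $D_\eta$. It has the same determinant as $D_\eta$.
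It satisfies \eqref{eq:local} and \eqref{eq:mean}, with matrices $\beta$ that
respect the weight spaces.

Choose a density $\eta_0$ for which $\overline D_{\eta_0}$ is invertible, and
use this map to identify $E'$ with $E$. Then $\overline D_{\eta_0}=I$, the
weight spaces of $H$ and $H'$ coincide, and $\tau(x,h)$ has the same semisimple
part as $h$. Let $U<H$ and $U'<H'$ be the subgroups of unipotent elements, and
let $\mathfrak u$ be the Lie algebra of $U$.

\begin{lemma}\label{lem:pde}
We have $U=U'$. For every density $\eta$ and every $M\in\mathfrak u$,
\[
\overline D_\eta M=M\overline D_\eta=M .
\]
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(E)$ and $u\in U$. Put $h=ua_t$, where
$t=C_1\log(2+\|u\|)$ and $C_1$ is so large that $\|h\|\le1$. For $y$ in a
bounded set, \eqref{eq:lip} gives $\tau(y,h)=\tau(0,u)w(y)$ with $w(y)\in H'$
of length $O(t)$. The matrices $w(y)$ and $a_t$ have the same semisimple part,
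and this part commutes with $\beta(y)$. So \eqref{eq:mean} and (F2) give
\begin{equation}\label{eq:polylog}
\tau(0,u)^{-1}\overline D_\eta\,u=\int w(y)\beta(y)a_t^{-1}\,dy
=O\big(\log^m(2+\|u\|)\big).
\end{equation}

Take $\eta=\eta_0$ and $u=\exp(sM)$. Since $\tau(0,u)\in U'$,
Lemma~\ref{lem:chev} shows that $U\subset U'$. By symmetry the dimensions
agree, so $U=U'$. The matrix $\tau(0,u)^{-1}u$ has determinant one, so its
inverse also grows at most like a power of $\log s$. By \eqref{eq:polylog}, the
same is then true of $e^{-sM}\overline D_\eta e^{sM}$, for every $\eta$. This
is a polynomial in $s$, hence constant. Thus
$\overline D_\eta M=M\overline D_\eta$.

Let $\psi$ be the $E_\lambda$-component of $\Phi_\eta$, and let
$v\in E_\lambda$. Applied to the translates of $\eta$, the commutation relation
says that $\partial_{Mv}\psi=M\partial_v\psi$. Therefore
\[
\partial_{Mv}^k\psi=M^k\partial_v^k\psi=0\qquad(k\ge\dim E).
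\]
So for every $w\in E$, the function $\partial_w\psi$ is a polynomial on each
line in the direction $Mv$. By Lemma~\ref{lem:deriv}(a), it is constant on each
such line. Hence $\partial_w\partial_{Mv}\psi=0$ for all $w$, and
$\partial_{Mv}\psi$ is constant.

The distribution $\eta\mapsto\overline D_\eta M$ is thus invariant under
translations. It is therefore given by
$\overline D_\eta M=(\int\eta)\,\overline D_{\eta_0}M=(\int\eta)M$. \qed
\end{proof}

\emph{Completion of the proof.} We return to the whole space $E$, which we
identify with $E'$ block by block as above. For a tensor product $\eta$ of
densities on the blocks, let $\overline D_\eta$ be the direct sum of the
corresponding matrices. Let $\theta$ be the tensor product of the densities
fixed earlier. All matrices below preserve the weight spaces.

Let $\mathfrak n=\bigoplus_i\mathfrak u_i$, where $\mathfrak u_i$ is the
algebra of Lemma~\ref{lem:pde} for the $i$-th block. It is normalized by $H$
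and by $H'$. By that lemma, all $\overline D_\eta$ lie in
\[
\mathcal A=\{A:\ AM=MA=M\text{ for all }M\in\mathfrak n\}.
\]
Put $W_1=\operatorname{span}(\mathfrak nE)$, $W_0=\{v:\mathfrak nv=0\}$ and
$W=W_1\oplus E/W_0$. Both $H$ and $H'$ act on $W$, and every $A\in\mathcal A$
induces the identity on $W$.

From now on, $U'$ denotes the group of unipotent elements of the full group
$H'$. Its Lie algebra $\mathfrak u'$ is contained in $\mathfrak n$. Put
\[
\mathfrak z=\{Z\in\mathfrak u':\ Z\mathfrak n=\mathfrak nZ=0\}.
\]
This is an ideal in the Lie algebra of $H'$, and $\mathfrak z^2=0$. The kernel
of the action of $U'$ on $W$ is $\exp\mathfrak z=I+\mathfrak z$. Moreover,
\begin{equation}\label{eq:add}
(I+Z)A=A+Z\in\mathcal A\qquad(Z\in\mathfrak z,\ A\in\mathcal A).
\end{equation}

Fix $h\in H$ and put $h'=\tau(0,h)$. By \eqref{eq:local},
$\overline D_{\theta_{y,h}}=\tau(y,h)\beta(y)h^{-1}$, with $\beta(y)$ bounded
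uniformly in $y$ and $h$. On $W$ we have $\beta(y)=\tau(y,h)^{-1}h$. This map
has determinant one on $W$, because $\tau(y,h)$ and $h$ have the same
semisimple part. So its inverse on $W$ is bounded as well. It follows that
\[
h'^{-1}\tau(y,h)=(h'^{-1}h)\big(\tau(y,h)^{-1}h\big)^{-1}\in U'
\]
is bounded on $W$. By (F1), $\tau(y,h)\in(I+\mathfrak z)h'\mathcal C$ for a
compact set $\mathcal C$ that is independent of $y$ and $h$. Using
\eqref{eq:add}, we find a closed ball $\mathcal B$ of matrices such that
\begin{equation}\label{eq:convex}
\overline D_{\theta_{y,h}}\in\mathcal M_h:=\mathfrak z+\tau(0,h)\,\mathcal
B\,h^{-1}\qquad\text{for all }y\in E,\ h\in H .
\end{equation}
Each $\mathcal M_h$ is closed and convex.

Given $h^1=I,h^2,\dots,h^k\in H$, consider the density
$\theta_{0,h^1}*\dots*\theta_{0,h^k}$. Any translate $\eta$ of it is, for each
$l$, an average of the densities $\theta_{y,h^l}$. By \eqref{eq:convex},
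$\overline D_\eta$ lies in every $\mathcal M_{h^l}$. By
Lemma~\ref{lem:deriv}(b), we can choose the translate so that
$|\det\overline D_\eta|\ge c_0$, with $c_0>0$ independent of the $h^l$.

By \eqref{eq:add}, adding an element of $\mathfrak z$ to a member of $\mathcal
A$ changes neither its determinant nor its membership in $\mathcal A$ or
$\mathcal M_h$. Hence the compact sets
\[
\{A\in\mathcal A\cap\tau(0,I)\mathcal B:\ |\det A|\ge c_0\}\cap\mathcal M_h,
\qquad h\in H,
\]
have the finite intersection property. Let $L$ be a common element. It is
invertible, and \eqref{eq:add} gives
\begin{equation}\label{eq:final}
Lh\in(I+\mathfrak z)\,\tau(0,h)\,\mathcal B\qquad\text{for all }h\in H .
\end{equation}

Let $Y$ belong to the Lie algebra of $H$. Choose $Y'$ in the Lie algebra of
$H'$ with the same semisimple part. The semisimple parts cancel in
\[
A(s)=e^{-sY'}Le^{sY}L^{-1},
\]
so $A$ is a polynomial map into $\mathrm{SL}(E)$. By \eqref{eq:final},
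$A(s)\in U'\mathcal BL^{-1}$ for all $s$. Lemma~\ref{lem:chev} gives
$A(s)\in U'$. Thus $LHL^{-1}\subset H'$. By symmetry $\dim H=\dim H'$, and
therefore $LHL^{-1}=H'$. \qed

\section{Examples and applications}\label{sec:appl}

We first remove rotations from the action. Let $H<\GL(\R^d)$ be a connected
nilpotent Lie subgroup. Decompose $\mathbb C^d$ into the generalized weight
spaces of its Lie algebra $\mathfrak h$. For $Y\in\mathfrak h$, let $Y^e$ act
as $\sqrt{-1}\,\operatorname{Im}\chi(Y)$ on the space of weight $\chi$, and put
$Y^\flat=Y-Y^e$. The matrices $Y^e$ are real and commute with $\mathfrak h$.
Their exponentials have as closure a compact torus $T$. The map
$Y\mapsto Y^\flat$ is a homomorphism, and $Y^\flat$ has the Jordan blocks of
$Y$, with every eigenvalue replaced by its real part. We put
$H^\flat=\exp\{Y^\flat:Y\in\mathfrak h\}$, so that $TH=TH^\flat$.

\subsection{The groups $\R^m\rtimes_Y\R$}

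The following theorem provides the classification asked about in
\cite[Remark 5.8]{FK}.

\begin{theorem}\label{thm:cyclic}
Let $Y$ and $Y'$ be arbitrary real square matrices, of sizes $m$ and $m'$. Then
$\R^m\rtimes_Y\R$ and $\R^{m'}\rtimes_{Y'}\R$ are quasi-isometric if and only
if $m=m'$ and $Y'^\flat$ is conjugate to $cY^\flat$ for some real $c\ne0$.
\end{theorem}

\begin{proof}
The groups defined by $Y$ and $Y^\flat$ are both closed and cocompact in
$\R^m\rtimes(\R\times T)$. So we may assume that $Y$ and $Y'$ have real
eigenvalues, and sufficiency is then clear.

Write $\R^m=E\oplus E_0$ and $Y=Y_1\oplus Y_0$, with $Y_1$ invertible and $Y_0$
nilpotent. The group is $E\rtimes Q\in\mathscr C$, where
$Q=E_0\rtimes_{Y_0}\R$. By Theorem~\ref{thm:main}, $Y_1'$ is conjugate to
$cY_1$ for some $c\ne0$, and $Q_\infty\cong Q'_\infty$. The group $Q_\infty$
determines $\dim E_0$. It also determines the ranks of all powers of $Y_0$,
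since these are the dimensions of the terms of the lower central series. Hence
$Y_0'$ is conjugate to $Y_0$, and so to $cY_0$. \qed
\end{proof}

For $M\in\GL(m,\mathbb Z)$, the group $\mathbb Z^m\rtimes_{M^2}\mathbb Z$ is a
cocompact lattice in $\R^m\rtimes_Y\R$, where $e^Y=M^2$. So the theorem also
classifies all groups $\mathbb Z^m\rtimes_M\mathbb Z$ up to quasi-isometry,
including those where $M$ has Jordan blocks with eigenvalues on the unit
circle.

\subsection{Wavelet coorbit spaces of nilpotent dilation groups}

A closed group $H<\GL(\R^d)$ is \emph{admissible} if the dual action
$h\cdot\xi=h^{-T}\xi$ has an open orbit $\mathcal O$ of full measure with
compact stabilizers. Two admissible groups are \emph{coorbit equivalent} if,
for all $p$ and $q$, the norms of their coorbit spaces $\mathrm{Co}(L^{p,q})$
are equivalent on $L^2(\R^d)$. We need three facts from \cite{FK}.
\begin{enumerate}
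\item[(W1)] The action on $\mathcal O$ is proper, and $\mathcal O$ has finitely
many components (Lemmas 4.7 and 4.10 there). Hence the identity component $H^0$
has finite index in $H$.
\item[(W2)] There is an \emph{induced covering} of $\mathcal O$ by translates
$h_k\cdot S$ of one connected, open, relatively compact set $S$. For compact
$K\subset\mathcal O$, the number of its members that meet $h\cdot K$ is bounded
independently of $h\in H$ (Lemmas 2.9 and 2.10).
\item[(W3)] Two admissible groups are coorbit equivalent if and only if their
open orbits coincide and their induced coverings are \emph{weakly equivalent}.
The latter means that each member of either covering meets boundedly many
members of the other (Theorem 2.18).
\end{enumerate}
The affine groups $\R^d\rtimes H$ carry word metrics from compact generating
sets.

\begin{theorem}\label{thm:wav}
Let $H_1,H_2<\GL(\R^d)$ be admissible, with nilpotent identity components. The
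following are equivalent:
\begin{enumerate}
\item[(a)] $\R^d\rtimes H_1$ and $\R^d\rtimes H_2$ are quasi-isometric.
\item[(b)] $(H_1^0)^\flat$ and $(H_2^0)^\flat$ are conjugate in $\GL(\R^d)$.
\item[(c)] Some conjugate of $H_1$ is coorbit equivalent to $H_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $S_j=(H_j^0)^\flat$, and let $T_j$ be the corresponding torus.

(a)$\Rightarrow$(b): The groups $\R^d\rtimes H_j^0$ and $\R^d\rtimes S_j$ are
closed and cocompact in $\R^d\rtimes T_jS_j$. If $S_j$ had a zero weight, then
$H_j^0$ would have a joint eigenvector $v\in\mathbb C^d$ with eigenvalues of
modulus one. The function $\xi\mapsto|\xi^Tv|$ would be constant on an open
orbit of $H_j^0$, which is impossible. So $\R^d\rtimes S_j\in\mathscr C$, and
Theorem~\ref{thm:main} applies.

(b)$\Rightarrow$(c): After conjugation, $S_1=S_2$. We use the following
observation. Suppose that an open set has the form $\mathcal O=\Gamma\cdot K$,
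with $\Gamma$ a matrix group and $K$ compact. Then every connected group that
normalizes $\Gamma$ preserves $\mathcal O$. Indeed, for its elements $g$ near
the identity, $g\cdot\mathcal O=\Gamma\cdot(g\cdot K)\subset\mathcal O$.

With $\Gamma=H_j^0$, this shows that $T_j$ and $S_j$ preserve $\mathcal O_j$.
So $\mathcal O_j=S_j\cdot K_j$ with $K_j$ compact. With $\Gamma=S_2=S_1$, it
shows that $H_1^0$ preserves $\mathcal O_2$. Being dense, $\mathcal O_2$
contains every open orbit of $H_1^0$. Hence $\mathcal O_1\subset\mathcal O_2$,
and equality follows by symmetry.

Since $H_1^0\subset S_1T_1\subset H_2^0T_2T_1$, each member of the covering
induced by $H_1$ lies in $h\cdot K$, for some $h\in H_2$ and a fixed compact
set $K\subset\mathcal O_2$. The same holds with the groups exchanged. Now (W2)
and (W3) give coorbit equivalence.

(c)$\Rightarrow$(a): Assume that $H_1$ and $H_2$ are coorbit equivalent. Fix a
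closed ball $B_0$ in the common orbit, with centre $\xi_0$. Let $h_j\in H_j$
satisfy $h_1\cdot\xi_0=h_2\cdot\xi_0$. By (W2) and (W3), the connected set
$h_1\cdot B_0$ meets boundedly many members of the covering induced by $H_2$.
So each of its points is joined to $h_2\cdot\xi_0$ by a chain of boundedly many
such members. By properness, $h_1\cdot B_0\subset h_2\cdot K$ for a fixed
compact set $K$. Thus $h_1^{-1}h_2$ is bounded, and by symmetry so is its
inverse.

The two affine groups are therefore at finite Hausdorff distance in
$\R^d\rtimes\GL(\R^d)$. They are closed and compactly generated, so they are
quasi-isometric. \qed
\end{proof}

\begin{example}
Let $\mathcal A$ be a finite-dimensional commutative unital real algebra, all
of whose residue fields are $\R$. Its group of units $\mathcal A^\times$ acts
on $\mathcal A$ with real eigenvalues, and the identity component spans a copy
of $\mathcal A$ in $\operatorname{End}(\mathcal A)$. By Theorem~\ref{thm:main},
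two groups $\mathcal A\rtimes\mathcal A^\times$ are quasi-isometric exactly
when the algebras are isomorphic.

Similarly, consider the standard and Toeplitz shearlet groups with isotropic
scaling in dimension $d\ge3$. They are isomorphic as Lie groups, but they span
non-isomorphic matrix algebras \cite[Section 5.1]{FK}. So their affine groups
are not quasi-isometric, although by Lemma~\ref{lem:cone} the asymptotic cones
are bilipschitz equivalent. The theorem also shows that the group \eqref{eq:ex}
is not quasi-isometric to the product of $\R$ with hyperbolic $3$-space.
\end{example}

\begin{remark}
The implication (a)$\Rightarrow$(c) fails without nilpotency. Consider the
planar shearlet groups
\[
H_c=\left\{\pm\begin{pmatrix}a&b\\0&a^c\end{pmatrix}:a>0,\ b\in\R\right\}.
\]
The identity component of $\R^2\rtimes H_c$ is the extension of the Heisenberg
group by a derivation with eigenvalues $c$, $1-c$ and $1$. So the parameters
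$c$ and $1-c$ give quasi-isometric affine groups. A matrix that preserves the
common open dual orbit is upper triangular, and hence normalizes $H_c$. Since
distinct groups $H_c$ are not coorbit equivalent \cite[Section 6.2]{FK},
condition (c) fails for $H_c$ and $H_{1-c}$ when $c\ne1/2$.
\end{remark}

\section{Concluding remarks}

Within the class $\mathscr C$, Theorem~\ref{thm:main} determines the quotient
$G/\ker\rho$ up to isomorphism. For the nilpotent group $Q$ itself it gives
only $Q_\infty$. So we do not prove Cornulier's conjecture for all of
$\mathscr C$; that statement would contain the quasi-isometric classification
of nilpotent groups, as the case $E=0$. We also assume throughout that both
groups have abelian exponential radical.

For wavelet theory, Theorem~\ref{thm:wav} identifies the group whose abstract
coarse geometry classifies the coorbit spaces of a nilpotent dilation group, up
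to a linear change of variables: it is the affine group. Dilation groups with
anisotropic scaling and shearing generally lead to non-abelian exponential
radicals. Treating them would require a replacement for the tree coordinates
used in Section~\ref{sec:cones}.

\end{document}
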